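# A Generic Surrogate Framework and Tight Sample Complexity for Multistage Stochastic Convex Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many conditional samples are needed to compute an $\varepsilon$-optimal first decision in a convex stochastic program with $T$ random stages. The known general methods use about $\varepsilon^{-2T}$ samples, and it has been unclear whether this growth is necessary. For fixed $T$, we prove that the complexity is $\Theta(\varepsilon^{-2T})$ for Lipschitz costs in high dimension, $\Theta(\varepsilon^{-(T+1)})$ for smooth costs in high dimension, and $\tilde\Theta(d^{T-1}\varepsilon^{-2})$ for Lipschitz costs in dimension $d\le\varepsilon^{-2}$. The dimension-free upper bounds extend the stochastic surrogates of Kulunchakov and Mairal from one stage to a scenario tree. The lower bounds hold for all randomized adaptive algorithms. They confirm, in the sampling model, the intractability of multistage programs argued by Shapiro and Nemirovski.

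## 1 Introduction

This paper studies multistage stochastic programs, written recursively as

$$
\min_{y\in X}\big\{F(y):=f_o(y)+Q_o(y)\big\},\qquad Q_n(y)=\mathbb E_{c\sim n}[V_c(y)],\qquad V_n(x)=\min_{y\in X}\big\{f_n(x,y)+Q_n(y)\big\}. \tag{1}
$$

Here $n$ is a node of a scenario tree with root $o$ and depth $T$, and $c\sim n$ is a random child of $n$. At node $n$, the decision $y$ is taken after the parent's decision $x$. Leaves take no decision, so $V_n(x)=f_n(x)$ at depth $T$. The case $T=1$ is ordinary stochastic convex optimization, and in the usual terminology (1) has $T+1$ stages. No independence between stages is assumed.

The set $X\subset\mathbb R^d$ is convex and compact, with Euclidean diameter at most $D$. Each $f_n$ is finite and jointly convex on the whole space. At feasible points, the $x$-block of each of its subgradients has norm at most $G$. In the *smooth case*, $\nabla f_n$ is also $L$-Lipschitz; otherwise we set $L=\infty$. Expectations are assumed finite and selections measurable. The reader may think of finite trees, since no bound depends on the number of children.

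The costs are known functions of the node, but the transition probabilities are unknown. One *sample* is an independent draw of a child of a node already seen. Let $N^\star$ be the least worst-case expected number of samples with which a randomized algorithm can guarantee $\mathbb E[F(\hat y)-F^\star]\le\varepsilon$, with $\hat y\in X$. We write

$$
S=\frac{G^2D^2}{\varepsilon^2}\qquad\text{and}\qquad \kappa=\frac{LD^2}{\varepsilon},
$$

and $c,C$ denote positive universal constants when they appear in bounds.

For $T=1$, it is classical that $N^\star=\Theta(S)$, whatever $d$ and $L$ are [16, 17]. For larger $T$, sample average approximation uses about $(dS)^T$ scenarios [22, 23], and dynamic stochastic approximation uses about $S^T$ [14]. From estimates of the first kind, Shapiro and Nemirovski [23] argued that multistage programs are intractable in general. To our knowledge, no matching lower bound for arbitrary algorithms has been proved, and the correct power of $1/\varepsilon$ was unknown even for $T=2$.

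**Main contribution.** We show that each additional stage multiplies the complexity by the smallest of $d$, $\kappa$ and $S$.

**Theorem 1 (Sample complexity of multistage programs).** *For all $T,d\ge1$, $S\ge2^{10}$ and $\kappa\in[1,\infty]$,*

$$
(CT)^{-CT}\,S\,\min\{d,\kappa,S\}^{T-1}\;\le\;N^\star\;\le\;(CT)^{CT}\,S\,\min\{d\log^3S,\;\kappa,\;S\}^{T-1}. \tag{2}
$$

For fixed $T$ and $d\ge\min\{\kappa,S\}$, the two sides agree up to a constant factor. Thus $S^T$ is optimal for Lipschitz costs in high dimension. Smoothness does not help when $T=1$, yet it nearly halves the exponent of $1/\varepsilon$ when $T$ is large. In fixed dimension, the exponent is $2$ for every horizon.

**Other contributions.** Our starting point is an idea of Kulunchakov and Mairal [10]. An accelerated method can be driven by the exact minimizers of random surrogates that bound the objective from below *only in expectation, at a point chosen before the surrogate is drawn*. We impose this condition jointly in the current decision and in the parent's decision. This has two consequences:

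1. Averaging the surrogates of a node gives a valid model for its parent, and the errors of successive stages only add up.
2. For smooth costs, the slack in the same condition controls the variance of that model. This yields the new rate $S\kappa^{T-1}$ with a method that uses only gradients and projections.

## 2 Related Work on Multistage Programs and Nested Sampling

The bounds of [22, 23] are sufficient sample sizes for sample average approximation. Reaiche [19] proved that exponential growth in the horizon is necessary for that particular method. Swamy and Shmoys [24] obtained sample sizes that are polynomial for fixed $T$, for a class of linear programs.

The closest work is that of Lan and Zhou [14]. They pass approximate stochastic subgradients from each stage to the previous one and obtain the rate $\varepsilon^{-2T}$, for stages linked by conic constraints. Corollary 3 below is the analogue of their result for (1), and we do not claim that rate as new. Zhang and Jaillet [27] study mirror descent over policies with lazy evaluation. Under stagewise independence, dual dynamic programming is polynomial in $T$ but exponential in $d$ [13].

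The hardness results of [6] concern computation rather than samples. The lower bounds of [9] concern a prescribed biased gradient oracle.

We use multilevel Monte Carlo [3, 7], which has been applied to strongly convex inner problems in [1, 8]. It has also been applied recursively to nested expectations [25] and to their optimization over one outer decision [21]. In (1), every stage contains its own $d$-dimensional minimization, without strong convexity. Our lower bound borrows linear secret sharing [15] and the idea that membership in a linear code can be hard to test [2].

## 3 Preliminaries: Cuts that Are Valid in Expectation

Partial minimization and averaging preserve convexity and Lipschitz constants, so every $V_n$ and $Q_n$ is convex and $G$-Lipschitz on $X$.

**Cut oracles.** Let $\delta\ge0$ and $\sigma\ge G$. A *$(\delta,\sigma)$-oracle* for a function $Q$ takes $v\in X$ and, using fresh randomness, returns $g$ such that

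$$
\mathbb E\|g\|^2\le\sigma^2\qquad\text{and}\qquad Q(v)+\langle\mathbb E[g],y-v\rangle\le Q(y)+\delta\quad\text{for all }y\in X. \tag{3}
$$

The bias is measured in function values, and an individual cut need not lie below $Q$.

**From children to parents.** Suppose that we have a $(\delta,\sigma)$-oracle for $V_c$ at every child $c$ of $n$. Drawing $c\sim n$ and calling its oracle then gives a $(\delta,\sigma)$-oracle for $Q_n$. At a leaf, a subgradient is a $(0,G)$-oracle. It remains to turn an oracle for $Q_n$ into an oracle for $V_n$.

## 4 Generic Surrogate Schemes on a Scenario Tree

Fix a non-leaf node and a parent decision $x\in X$. We drop the index $n$ and write $\Phi(x,y)=f(x,y)+Q(y)$. At the root, $f$ does not depend on $x$. Let $A_k=k(k+1)/2$ and $\alpha_k=2/(k+1)$.

At iteration $k$, the oracle returns $g_k$ at a point $v_{k-1}$. We choose an affine function $\ell_k$ of both decisions, with slope $(a_k,b_k)$, and form the model and the surrogate

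$$
M_k(x',v)=\ell_k(x',v)+Q(v_{k-1})+\langle g_k,v-v_{k-1}\rangle,\qquad h_k(v)=kM_k(x,v)+\frac\lambda2\|v-v_{k-1}\|^2 .
$$

The unknown constant $Q(v_{k-1})$ matters only in the analysis. With $\Delta_k=v_k-v_{k-1}$ and a parameter $L_0\ge0$, we require three properties.

- $(\mathcal H_1)$ The point $v_k$ is the exact minimizer of $h_k$ over $X$.
- $(\mathcal H_2)$ We have $\ell_k\le f$ and $\|a_k\|\le G$. By (3), this implies $\mathbb E[M_k(x',y')]\le\Phi(x',y')+\delta$ for all deterministic $x',y'\in X$.
- $(\mathcal H_3)$ We have $A_kf(x,y_k)\le A_{k-1}f(x,y_{k-1})+k\ell_k(x,v_k)+L_0\|\Delta_k\|^2+2Gk\|\Delta_k\|$.

> **Algorithm 1: Accelerated surrogate scheme at one node**
>
> **Input:** parent decision $x$; a $(\delta,\sigma)$-oracle for $Q$; number of iterations $K$.
>
> **Initialization:** $y_0=v_0$, a fixed point of $X$; $\lambda=4L_0+4\sigma K^{3/2}/D$.
>
> **For** $k=1,\dots,K$:
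> 1. Call the oracle at $v_{k-1}$ to obtain $g_k$.
> 2. Choose $\ell_k$ and $v_k$, and set $y_k=(1-\alpha_k)y_{k-1}+\alpha_kv_k$, so that $(\mathcal H_1)$–$(\mathcal H_3)$ hold.
>
> **Output:** the decision $y_K$ and the slope $\bar a=A_K^{-1}\sum_{k=1}^K k\,a_k$.

The three conditions are adapted from [10], and the averaging weights are those of [11]. The oracle is called at $v_{k-1}$ rather than at an extrapolated point, in the spirit of gradient sliding [12]. This prevents the accumulation of $\delta$ that accelerated methods usually suffer [4].

**Proposition 2 (Convergence analysis for Algorithm 1).** *Let $e_K=4L_0D^2/K^2+12\sigma D/\sqrt K$. For every $x'\in X$,*

$$
\mathbb E[\Phi(x,y_K)]+\langle\mathbb E[\bar a],x'-x\rangle\le V(x')+\delta+e_K. \tag{4}
$$

*In particular, $\mathbb E[\Phi(x,y_K)]-V(x)\le\delta+e_K$, and returning $\bar a$ is a $(\delta+e_K,G)$-oracle for $V$.*

The proof is in Appendix C.1. We use three kinds of surrogates.

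**Gradient surrogate.** In the smooth case, let $\ell_k$ be the tangent to $f$ at $(x,w_k)$, where $w_k=(1-\alpha_k)y_{k-1}+\alpha_kv_{k-1}$. Then $v_k$ is the projection of $v_{k-1}-k(b_k+g_k)/\lambda$ onto $X$. Smoothness gives $f(x,y_k)\le\ell_k(x,y_k)+\frac L2\alpha_k^2\|\Delta_k\|^2$. Since $\ell_k$ is affine, $\ell_k\le f$ and $A_k\alpha_k^2\le2$, condition $(\mathcal H_3)$ holds with $L_0=L$.

**Proximal surrogate.** In general, let $v_k$ minimize $k[f(x,v)+\langle g_k,v\rangle]+\frac\lambda2\|v-v_{k-1}\|^2$ over $X$. The optimality condition provides a subgradient $b_k$ of $f(x,\cdot)$ at $v_k$. It extends to some $(a_k,b_k)\in\partial f(x,v_k)$ by Lemma 9. Let $\ell_k$ be the corresponding tangent. Then $v_k$ also minimizes $h_k$, and $(\mathcal H_3)$ holds with $L_0=0$ by convexity.

**Subgradient surrogate.** If the $y$-blocks of the subgradients are also bounded by $G$, let $\ell_k$ be a tangent at $(x,v_{k-1})$. Then $f(x,v_k)\le\ell_k(x,v_k)+2G\|\Delta_k\|$, so $(\mathcal H_3)$ again holds with $L_0=0$.

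**Corollary 3 (Lipschitz costs).** *Nesting Algorithm 1 gives $N^\star\le(CT^2S)^T$. Gradients or subgradients and projections suffice if $\kappa\le S^2$, or if the subgradient surrogate applies.*

Acceleration is what extends the range of the gradient surrogate from $\kappa\le S$ to $\kappa\le S^2$.

### 4.1 Variant with Multilevel Cuts for Smooth Costs

Assume now that $1\le\kappa\le S$ and $T\ge2$, and use gradient surrogates. Let $y^\star$ minimize $\Phi(x,\cdot)$ over $X$, and set $a^\star=\nabla_xf(x,y^\star)$. A tangent whose slope is far from $a^\star$ lies well below $f$ at $(x,y^\star)$. The proof of (4) leaves little room for such tangents.

**Proposition 4 (The slack controls the variance).** *With gradient surrogates,*

$$
\mathbb E\|\bar a-a^\star\|^2\le2L(\delta+e_K).
$$

Short runs can therefore serve as control variates for long ones. Let $\eta=\varepsilon/T$, $\eta_j=4^j\eta$ and $\bar\eta=\min\{G^2/L,\,LD^2\}$. The assumption $1\le\kappa\le S$ gives $\eta\le\bar\eta\le GD$. Let $J$ be the largest integer with $\eta_J\le\bar\eta$. For $0\le j\le J$, set

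$$
K_j=\left\lceil\frac{576\,\sigma^2D^2}{\eta_j^2}\right\rceil\qquad\text{and}\qquad p_j=\frac{8^j\eta^2}{G^2D^2}\le\frac{\eta_j^2}{G^2D^2}\le1 .
$$

Write $\bar a^{(j)}$ for the slope returned by Algorithm 1 with $K=K_j$. Also let $\bar a^{(J+1)}=\nabla_xf(x,v_0)$, which needs no sample.

> **Algorithm 2: Multilevel cut at one node**
>
> **Input:** parent decision $x$; a $(\delta,\sigma)$-oracle for $Q$.
>
> **Initialization:** $g=\bar a^{(J+1)}$.
>
> **For** $j=0,\dots,J$: independently with probability $p_j$, compute fresh copies of $\bar a^{(j)}$ and $\bar a^{(j+1)}$, and add $(\bar a^{(j)}-\bar a^{(j+1)})/p_j$ to $g$.
>
> **Output:** $g$.

**Proposition 5 (Analysis of Algorithm 2).** *If $\delta\le(T-1)\eta$, then Algorithm 2 is a $(\delta+\eta,\;17T\sqrt\kappa\,G)$-oracle for $V$. It calls the oracle for $Q$ at most $2308\,\sigma^2/G^2$ times in expectation.*

Both propositions are proved in Appendix C. The bound on the second moment of the output does not depend on $\sigma$, so it does not grow along the tree.

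**Corollary 6 (Smooth costs).** *If $1\le\kappa\le S$, an expected total of $(CT^2)^T\,S\,\kappa^{T-1}$ samples, gradient evaluations and projections suffices to reach $\mathbb E[F(\hat y)-F^\star]\le\varepsilon$.*

### 4.2 Exploiting Low Dimension

When $d$ is small, a node can pass a model of its entire value function to its parent. The parent forms a multilevel combination of these models and minimizes it. This surrogate may be nonconvex, so the next result concerns samples only.

**Proposition 7 (Low dimension).** *For $T\ge2$ and $S\ge2^{10}$, we have $N^\star\le CS\,\big(Cd\,(T+\log S)^3\big)^{T-1}$.*

The proof is in Appendix C.3. The table summarizes the rates for fixed $T$, $G$, $D$ and, in the second row, fixed $L$.

| Setting | Earlier general rate | Complexity | New here |
|---|---|---|---|
| Lipschitz, $d\ge\varepsilon^{-2}$ | $\varepsilon^{-2T}$ | $\Theta(\varepsilon^{-2T})$ | lower bound |
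| Smooth, $d\ge\varepsilon^{-1}$ | $\varepsilon^{-2T}$ | $\Theta(\varepsilon^{-(T+1)})$ | both bounds |
| Lipschitz, $d\le\varepsilon^{-2}$ | $\varepsilon^{-2T}$ | $\tilde\Theta(d^{T-1}\varepsilon^{-2})$ | both bounds |

## 5 A Matching Lower Bound

**Proposition 8 (Lower bound).** *Let $W=\min\{d,\kappa,S\}$. Under the assumptions of Theorem 1,*

$$
N^\star\ge c\,T^{-11}\,S\left(\frac{c\,W}{T^4}\right)^{T-1}.
$$

We describe the instance here, for $T\ge2$, and analyze it in Appendix D. Every non-leaf node has a hidden label. The labels of its children are shares of its own label, so a small fraction of them reveals nothing about it. The convex program nevertheless reconstructs the label of the root.

**Codes.** Let $\rho=1/(32T)$, let $q$ be a prime in $[256T,512T]$, let $\tau\ge2$ be an integer, and set $m=2\tau q^2$. Lemma 11 provides nonempty sets $\mathcal C_b\subset\mathbb F_q^m$, indexed by $b\in\mathbb F_q$, with two properties:

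- **(P1)** Words in different sets agree in at most $\rho m$ positions.
- **(P2)** For a uniform word in $\mathcal C_b$, the joint law of any $2\tau$ positions does not depend on $b$.

**Tree.** Each node of depth less than $T-1$ has $m$ equally likely children. The root receives a uniform label in $\mathbb F_q$. A node of depth less than $T-1$ with label $b$ draws a uniform word $s\in\mathcal C_b$, with fresh randomness, and gives the label $s_j$ to its $j$th child. All these draws are made once and define the instance.

We call the nodes of depth $T-1$ *coins*. A coin with label $b$ has the word $s=(b,\dots,b)$. Its children are leaves indexed by $z\in\mathbb F_q$, with probabilities

$$
P_b(z)=\frac{1-\beta}q+\beta\,\mathbf 1\{z=b\},\qquad\beta=\frac{32\varepsilon}{GD}\le1 .
$$

**Costs.** Let $\Sigma$ be the probability simplex on $\mathbb F_q$, with vertices $e_b$. We write decisions as $y=(y_1,\dots,y_m)\in\Sigma^m$. The actual set $X$ is $\Sigma^m$ scaled by $D/\sqrt{2m}$ and padded with zeros. For a word $s$, let $e_s=(e_{s_1},\dots,e_{s_m})$. Define

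$$
\Gamma=\operatorname{conv}\big\{(\sqrt m\,e_b,\;e_s):b\in\mathbb F_q,\ s\in\mathcal C_b\big\},
$$

where at a coin $\mathcal C_b$ is replaced by $\{(b,\dots,b)\}$. Let $\gamma=16\varepsilon$. The root has cost zero. A non-leaf node that is a $j$th child, and a leaf with index $z$, have the respective costs

$$
f_n(x,y)=\frac{\gamma}{2\rho m}\operatorname{dist}^2\big((\sqrt m\,x_j,\,y),\,\Gamma\big)\qquad\text{and}\qquad f_n(x)=-\frac{GD}{2m}\sum_{i=1}^mx_i(z). \tag{5}
$$

No cost depends on the hidden labels. Only the leaf probabilities do.

**Consequences and limitations.** Taking $d$, $\kappa$ and $S$ of order $T^5$ gives $N^\star\ge T^{\Omega(T)}$. Hence no algorithm has sample complexity polynomial in $T$, $d$ and $1/\varepsilon$, even for smooth costs.

Replacing the penalty in (5) by the constraint $(\sqrt m\,x_j,y)\in\Gamma$ gives a multistage linear program with relatively complete recourse, and the argument of Appendices D.2–D.4 still applies. However, $\Gamma$ has exponentially many vertices, and we do not prove the bound for linear programs of polynomial size. Theorem 1 also leaves a factor $T^{O(T)}$ undetermined, as well as logarithmic factors in low dimension.

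## References

[1] H. Asi, Y. Carmon, A. Jambulapati, Y. Jin, and A. Sidford. Stochastic bias-reduced gradient methods. *NeurIPS*, 2021.

[2] E. Ben-Sasson, P. Harsha, and S. Raskhodnikova. Some 3CNF properties are hard to test. *SIAM J. Comput.*, 2005.

[3] J. Blanchet and P. Glynn. Unbiased Monte Carlo for optimization and functions of expectations via multi-level randomization. *Winter Simulation Conference*, 2015.

[4] O. Devolder, F. Glineur, and Y. Nesterov. First-order methods of smooth convex optimization with inexact oracle. *Math. Program.*, 2014.

[5] J. Duchi, S. Shalev-Shwartz, Y. Singer, and A. Tewari. Composite objective mirror descent. *COLT*, 2010.

[6] M. Dyer and L. Stougie. Computational complexity of stochastic programming problems. *Math. Program.*, 2006.

[7] M. Giles. Multilevel Monte Carlo path simulation. *Oper. Res.*, 2008.

[8] Y. Hu, J. Wang, Y. Xie, A. Krause, and D. Kuhn. Contextual stochastic bilevel optimization. *NeurIPS*, 2023.

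[9] Y. Hu, S. Zhang, X. Chen, and N. He. Biased stochastic first-order methods for conditional stochastic optimization and applications in meta learning. *NeurIPS*, 2020.

[10] A. Kulunchakov and J. Mairal. A generic acceleration framework for stochastic composite optimization. *NeurIPS*, 2019.

[11] G. Lan. An optimal method for stochastic composite optimization. *Math. Program.*, 2012.

[12] G. Lan. Gradient sliding for composite optimization. *Math. Program.*, 2016.

[13] G. Lan. Complexity of stochastic dual dynamic programming. *Math. Program.*, 2022.

[14] G. Lan and Z. Zhou. Dynamic stochastic approximation for multi-stage stochastic optimization. *Math. Program.*, 2021.

[15] J. Massey. Minimal codewords and secret sharing. *Swedish–Russian Workshop on Information Theory*, 1993.

[16] A. Nemirovski, A. Juditsky, G. Lan, and A. Shapiro. Robust stochastic approximation approach to stochastic programming. *SIAM J. Optim.*, 2009.

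[17] A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.

[18] Y. Nesterov. *Introductory Lectures on Convex Optimization*. Kluwer, 2004.

[19] M. Reaiche. A note on sample complexity of multistage stochastic programs. *Oper. Res. Lett.*, 2016.

[20] R. T. Rockafellar. *Convex Analysis*. Princeton University Press, 1970.

[21] B. Şen, Y. Hu, and D. Kuhn. Multistage conditional compositional optimization. Preprint, 2026.

[22] A. Shapiro. On complexity of multistage stochastic programs. *Oper. Res. Lett.*, 2006.

[23] A. Shapiro and A. Nemirovski. On complexity of stochastic programming problems. In *Continuous Optimization*, Springer, 2005.

[24] C. Swamy and D. Shmoys. Sampling-based approximation algorithms for multistage stochastic optimization. *SIAM J. Comput.*, 2012.

[25] Y. Syed and G. Wang. Optimal randomized multilevel Monte Carlo for repeatedly nested expectations. *ICML*, 2023.

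[26] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

[27] J. Zhang and P. Jaillet. Efficient online mirror descent stochastic approximation for multi-stage stochastic programming. Preprint, 2025.

## A Useful Results and Definitions

**Lemma 9 (Convex analysis; [20, Thm. 23.9], [18, Thm. 2.1.5]).** *Let $f$ be finite and convex on $\mathbb R^d\times\mathbb R^d$. Every subgradient of $f(x,\cdot)$ at $y$ is the second block of a subgradient of $f$ at $(x,y)$. If $f$ is $L$-smooth, then for all $z,z'$,*

$$
f(z')\ge f(z)+\langle\nabla f(z),z'-z\rangle+\frac1{2L}\|\nabla f(z')-\nabla f(z)\|^2 .
$$

**Lemma 10 (Standard sub-Gaussian bounds; see [26] and Azuma's inequality).** *The norm $\|Z\|_{\psi_2}=\inf\{s>0:\mathbb E e^{Z^2/s^2}\le2\}$ has the following properties.*

1. *$\mathbb E|Z|\le\|Z\|_{\psi_2}\le\frac54\|Z\|_\infty$.*
2. *For independent $Z_i$, $\|\sum_i(Z_i-\mathbb EZ_i)\|_{\psi_2}^2\le C\sum_i\|Z_i\|_{\psi_2}^2$.*
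3. *A sum of $K$ martingale differences bounded by $B$ has norm at most $CB\sqrt K$.*
4. *For arbitrary $Z_1,\dots,Z_N$, $\|\max_i|Z_i|\|_{\psi_2}\le C\sqrt{\log(2N)}\,\max_i\|Z_i\|_{\psi_2}$.*

**Lemma 11 (Existence of the codes).** *With the parameters of Section 5, there are nonempty sets $\mathcal C_b$ satisfying (P1) and (P2).*

*Proof.* Note that $\rho q\ge8$ and $\rho m/2\ge8\tau q$. Let $r=\lceil\rho m/(2\log q)\rceil$, so that $e^{\rho m/2}\le q^r\le qe^{\rho m/2}$. Fix a nonzero $\pi_0\in\mathbb F_q^r$, draw $\pi_1,\dots,\pi_m$ independently and uniformly in $\mathbb F_q^r$, and set

$$
\mathcal C_b=\{(\pi_1^\top w,\dots,\pi_m^\top w):w\in\mathbb F_q^r,\ \pi_0^\top w=b\}.
$$

Let $k=\lceil\rho m\rceil$. For a fixed $w\ne0$, at least $k$ of the values $\pi_j^\top w$ vanish with probability at most $\binom mkq^{-k}\le(e/(\rho q))^k\le e^{-\rho m}$. By a union bound over $w$, property (P1) fails with probability at most $qe^{-8\tau q}<1/2$.

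The probability that $\pi_0$ lies in the span of some $2\tau$ of the vectors $\pi_1,\dots,\pi_m$ is at most

$$
\binom m{2\tau}q^{2\tau-r}\le(eq^3)^{2\tau}e^{-8\tau q}<\frac12 .
$$

Fix vectors for which neither event occurs. For any $2\tau$ positions, there is then a vector $w_0$ with $\pi_0^\top w_0=1$ and $\pi_j^\top w_0=0$ at those positions. Translating $w$ by multiples of $w_0$ changes $b$ and leaves those positions unchanged. This proves (P2). ∎

## B Details about Complexity Results

In both nested schemes, $\eta=\varepsilon/T$, and each stage adds $\eta$ to the bias. The oracle for $Q_n$ at depth $t$ therefore has bias $(T-1-t)\eta$. Running Algorithm 1 at the root with $e_K\le\eta$ gives expected error at most $\varepsilon$.

### B.1 Proof of Corollary 3

Use Algorithm 1 at every non-leaf node, with $\sigma=G$ and $K=\lceil576T^2S\rceil$. Then $12GD/\sqrt K\le\eta/2$. Moreover, $4L_0D^2/K^2\le\eta/2$ if $L_0=0$, and also if $L_0=L$ and $\kappa\le S^2$. The number of samples is $K+\dots+K^T\le2K^T$. ∎

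### B.2 Proof of Corollary 6

The case $T=1$ is covered by Corollary 3. For $T\ge2$, use Algorithm 2 at depths $1,\dots,T-1$.

At depth $T-1$ we have $\sigma=G$, so one call draws at most $C$ children in expectation. At smaller depths we have $\sigma=17T\sqrt\kappa\,G$, so one call draws at most $CT^2\kappa$ children in expectation. These bounds hold for every node and every input.

At the root, run Algorithm 1 for $K_0\le CT^4\kappa S$ iterations. This gives $e_{K_0}\le\eta$ by (7) below. By the tower property, the expected number of samples is at most

$$
CT^4\kappa S\,(CT^2\kappa)^{T-2}\le(CT^2)^T\,S\,\kappa^{T-1}.
$$

Each sample accounts for a bounded number of gradient evaluations and projections. ∎

### B.3 Proof of Theorem 1

For the upper bound, take the best of Corollary 3, Corollary 6 and Proposition 7, and use $T+\log S\le2T\log S$. The lower bound follows from Proposition 8. ∎

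## C Proofs of the Upper Bounds

### C.1 Proof of Propositions 2 and 4

We have $y_K=A_K^{-1}\sum_kkv_k$. Summing $(\mathcal H_3)$ and applying Jensen's inequality to $Q$ gives

$$
A_K\Phi(x,y_K)\le\sum_{k=1}^K\Big(k\big[\ell_k(x,v_k)+Q(v_k)\big]+L_0\|\Delta_k\|^2+2Gk\|\Delta_k\|\Big).
$$

Since $Q$ is $G$-Lipschitz, $Q(v_k)\le Q(v_{k-1})+\langle g_k,\Delta_k\rangle+(G+\|g_k\|)\|\Delta_k\|$. As $L_0\le\lambda/4$, the $k$th term of the sum is at most

$$
h_k(v_k)-\frac\lambda4\|\Delta_k\|^2+k(3G+\|g_k\|)\|\Delta_k\|\le h_k(v_k)+\frac{k^2(3G+\|g_k\|)^2}\lambda .
$$

Fix $x',y'\in X$. By $(\mathcal H_1)$ and the $\lambda$-strong convexity of $h_k$,

$$
h_k(v_k)\le kM_k(x,y')+\frac\lambda2\|y'-v_{k-1}\|^2-\frac\lambda2\|y'-v_k\|^2 .
$$

Moreover, $M_k(x,y')=M_k(x',y')-\langle a_k,x'-x\rangle$ and $\mathbb E(3G+\|g_k\|)^2\le16\sigma^2$. After telescoping and taking expectations, the error terms are bounded by

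$$
\frac{\lambda D^2}2+\frac{16\sigma^2K^3}\lambda\le2L_0D^2+6\sigma DK^{3/2}\le A_Ke_K .
$$

We have thus shown that

$$
\mathbb E[\Phi(x,y_K)]+\langle\mathbb E[\bar a],x'-x\rangle\le\frac1{A_K}\sum_{k=1}^Kk\,\mathbb E[M_k(x',y')]+e_K. \tag{6}
$$

**Proof of Proposition 2.** Choose $y'$ to minimize $\Phi(x',\cdot)$ over $X$. This point is deterministic, so $(\mathcal H_2)$ turns (6) into (4). Taking $x'=x$ bounds the optimality gap. The oracle property follows from $\Phi(x,y_K)\ge V(x)$ and $\|\bar a\|\le G$. ∎

**Proof of Proposition 4.** Lemma 9 gives $\ell_k(x,y^\star)\le f(x,y^\star)-\|a_k-a^\star\|^2/(2L)$. Together with (3), this yields

$$
\mathbb E[M_k(x,y^\star)]\le V(x)+\delta-\frac1{2L}\mathbb E\|a_k-a^\star\|^2 .
$$

Apply (6) with $(x',y')=(x,y^\star)$. Its left side is at least $V(x)$, so

$$
\frac1{A_K}\sum_{k=1}^Kk\,\mathbb E\|a_k-a^\star\|^2\le2L(\delta+e_K).
$$

Jensen's inequality concludes the proof. ∎

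### C.2 Proof of Proposition 5

For $j\le J$, we have $L\eta_j\le G^2\le\sigma^2$. Using $K_j^2\ge K_j$, we get

$$
e_{K_j}\le\frac{4L\eta_j^2}{576\,\sigma^2}+\frac{\eta_j}2\le\eta_j. \tag{7}
$$

**Bias.** The expectations telescope, so $\mathbb E[g]=\mathbb E[\bar a^{(0)}]$. Proposition 2 and (7) give the cut inequality in (3) for $V$, with bias $\delta+\eta$.

**Second moment.** For $j\le J$, Proposition 4 gives

$$
\mathbb E\|\bar a^{(j)}-a^\star\|^2\le2L(\delta+\eta_j)\le2TL\eta_j .
$$

The last bound also holds for $j=J+1$, because $T\ge2$ and

$$
\|\bar a^{(J+1)}-a^\star\|^2\le\min\{4G^2,L^2D^2\}\le4L\bar\eta\le4L\eta_{J+1}.
$$

Hence $\mathbb E\|\bar a^{(j)}-\bar a^{(j+1)}\|^2\le4TL(\eta_j+\eta_{j+1})=20TL\eta_j$. The contribution of level $j$ to $g$ has second moment at most $20TL\eta_j/p_j=20T^2\kappa G^2\,2^{-j}$. By Minkowski's inequality,

$$
\big(\mathbb E\|g\|^2\big)^{1/2}\le G+\sqrt{20\kappa}\;TG\sum_{j\ge0}2^{-j/2}\le17T\sqrt\kappa\,G .
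$$

**Cost.** Since $\eta_j\le GD\le\sigma D$, we have $K_j\le577\sigma^2D^2/\eta_j^2$. The expected number of oracle calls is at most

$$
\sum_{j=0}^J2p_jK_j\le1154\,\frac{\sigma^2}{G^2}\sum_{j\ge0}2^{-j}=2308\,\frac{\sigma^2}{G^2}.\qquad∎
$$

### C.3 Proof of Proposition 7

Fix $x_0\in X$ and let $U_n(x)=V_n(x)-V_n(x_0)$, so that $|U_n|\le GD$. The *height* of a node is $T$ minus its depth. We prove the following claim by induction, for universal constants $C_1,C_2\ge1$.

*For each node $n$ of height $t\ge1$ and each integer $i\ge1$, one can build a random function $\hat U_{n,i}$ on $X$ from at most*

$$
N_t(i)=C_1\,4^i\,\big(C_2\,d\,(i+3t)^3\big)^{t-1}
$$

*samples, such that $\|\hat U_{n,i}(x)-U_n(x)\|_{\psi_2}\le2^{-i}GD$ for every $x\in X$.*

The same samples serve all values of $x$.

**Height one.** Draw leaves $c_1,\dots,c_K$ and put $\lambda=G\sqrt K/D$. For each $x$, run the composite method of [5]. It starts from a minimizer $y_1$ of $f_n(x,\cdot)$ over $X$ and sets

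$$
y_{k+1}=\arg\min_{y\in X}\Big\{f_n(x,y)+\langle g_k,y\rangle+\frac\lambda2\|y-y_k\|^2\Big\},\qquad g_k\in\partial f_{c_k}(y_k).
$$

Let $y^\star$ minimize $f_n(x,\cdot)+Q_n$ over $X$. Strong convexity and Young's inequality give

$$
f_n(x,y_{k+1})-f_n(x,y^\star)+\langle g_k,y_k-y^\star\rangle\le\frac{G^2}{2\lambda}+\frac\lambda2\big(\|y^\star-y_k\|^2-\|y^\star-y_{k+1}\|^2\big).
$$

Define $\hat V(x)=K^{-1}\sum_k[f_n(x,y_k)+U_{c_k}(y_k)]$ and $\zeta_k(y)=U_{c_k}(y)-Q_n(y)+Q_n(x_0)$. Then

$$
\frac1K\sum_k\zeta_k(y_k)\;\le\;\hat V(x)-V_n(x)+Q_n(x_0)\;\le\;\frac1K\sum_k\zeta_k(y^\star)+\frac{GD}{\sqrt K}.
$$

The left inequality follows from the definition of $V_n$. The right one follows by summing the previous display and using $f_n(x,y_1)\le f_n(x,y_{K+1})$ and the convexity of $f_{c_k}$.

Both sums consist of martingale differences bounded by $2GD$. The middle expression therefore has $\psi_2$-norm at most $CGD/\sqrt K$. Taking $K=C_14^i$ and $\hat U_{n,i}(x)=\hat V(x)-\hat V(x_0)$ proves the claim.

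**From height $t$ to height $t+1$.** Let $I=i+3$ and $\hat U_{c,0}=0$. For $j=1,\dots,I$, draw $R_j=C_0\,d\,I^2\,4^{I-j}$ independent children of $n$, where $C_0$ is a large universal integer. For each draw $c$, build $\hat U_{c,j}-\hat U_{c,j-1}$ from fresh samples. Average these differences within each level, and let $\hat Q$ be the sum of the $I$ averages.

At a fixed $y$, a difference at level $j$ has $\psi_2$-norm at most $C2^{-j}GD$. This holds conditionally on $c$, and hence unconditionally. Lemma 10 and telescoping give

$$
\|\hat Q(y)-\mathbb E\hat Q(y)\|_{\psi_2}^2\le\frac{C\,4^{-I}G^2D^2}{C_0\,d\,I}\qquad\text{and}\qquad\big|\mathbb E\hat Q(y)-Q_n(y)+Q_n(x_0)\big|\le2^{-I}GD .
$$

Take a $2^{-I}D$-net of $X$ with at most $(1+2^{I+1})^d$ points, and let $[y]$ be a nearest net point to $y$. For $C_0$ large enough, the largest fluctuation of $\hat Q$ over the net has $\psi_2$-norm at most $2^{-I}GD$. Define

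$$
Z=\sup_{y\in X}\big|\hat Q([y])-Q_n(y)+Q_n(x_0)\big| .
$$

Adding the bias and the discretization error, we obtain $\|Z\|_{\psi_2}\le4\cdot2^{-I}GD=2^{-i-1}GD$.

Set $\hat V(x)=\inf_{y\in X}\{f_n(x,y)+\hat Q([y])\}$ and $\hat U_{n,i}(x)=\hat V(x)-\hat V(x_0)$. The error of $\hat U_{n,i}$ is at most $2Z$, as required. The number of samples is at most

$$
\sum_{j=1}^I3R_jN_t(j)\le192\,C_0\,d\,I^3\cdot C_14^i\big(C_2\,d\,(I+3t)^3\big)^{t-1}\le N_{t+1}(i),
$$

provided that $C_2\ge192C_0$. This completes the induction.

**The root.** Build $\hat Q$ as above with $i=\lceil\log_2(2\sqrt S)\rceil$. Return an $\varepsilon/2$-minimizer $\hat y$ of $f_o(y)+\hat Q([y])$ over $X$. Then $\mathbb E[F(\hat y)-F^\star]\le2\mathbb E[Z]+\varepsilon/2\le\varepsilon$, and at most $N_T(i)$ samples are used. ∎

## D Proof of the Lower Bound

### D.1 Choice of parameters

The set $X$ of Section 5 has diameter $D$, and the leaf costs are linear with slope $G/\sqrt2$.

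The function $\frac12\operatorname{dist}^2(\cdot,\Gamma)$ is convex and $1$-smooth, and the map $(x,y)\mapsto(\sqrt m\,x_j,y)$ has norm $\sqrt m$. For each $u\in\Sigma$, there is some $y'\in\Sigma^m$ with $(\sqrt m\,u,y')\in\Gamma$. The distance in (5) is therefore at most $\sqrt{2m}$ at feasible points. After scaling, the smoothness constant and the gradient norm of the non-leaf costs are at most

$$
\frac{2m\gamma}{\rho D^2}=\frac{1024\,Tm\,\varepsilon}{D^2}\qquad\text{and}\qquad\frac{2\sqrt m\,\gamma}{\rho D}=\frac{1024\,T\sqrt m\,\varepsilon}D ,
$$

respectively. The instance is thus admissible when $mq\le d$, $1024\,Tm\le\kappa$ and $(1024\,T)^2m\le S$. Since $m=2\tau q^2$ and $q\le512T$, all three conditions hold for $\tau=\lfloor c_1W/T^4\rfloor$, with a small universal constant $c_1$.

If $T=1$ or $\tau<2$, Proposition 8 follows from the classical bound $N^\star\ge cS$ [17]. To obtain that bound in our model, take $X=[-D/2,D/2]$. Give the children of the root the costs $Gzx$, where $z\in\{-1,1\}$ has mean $\pm16\varepsilon/(GD)$, and set all other costs to zero. A decision of the wrong sign loses at least $8\varepsilon$. Finding the sign with probability $7/8$ requires $\Omega(S)$ samples in expectation.

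From now on, $T\ge2$ and $\tau\ge2$.

### D.2 A good decision reveals the label of the root

For a word $s$, let $\operatorname{agr}(s,y)=m^{-1}\sum_iy_i(s_i)$.

**Lemma 12 (One stage transmits the label).** *Let $n$ be a non-leaf $j$th child with label $b$ and word $s$. For all $x\in\Sigma^m$,*

$$
-\gamma x_j(b)-2\gamma\rho\;\le\;\min_{y\in\Sigma^m}\big\{f_n(x,y)-\gamma\operatorname{agr}(s,y)\big\}\;\le\;-\gamma x_j(b).
$$

*Proof.* Write $u=x_j$. For the upper bound, choose a word $s^{b'}\in\mathcal C_{b'}$ for each $b'$, with $s^b=s$, and take $y=\sum_{b'}u(b')e_{s^{b'}}$. The penalty vanishes and $\operatorname{agr}(s,y)\ge u(b)$.

For the lower bound, view $\ell=\gamma\,(u(b)+\rho-\operatorname{agr}(s,y))$ as an affine function of $(\sqrt m\,u,y)$. It is nonnegative on the generators of $\Gamma$ by (P1), which also holds for the constant words used at coins. Hence it is nonnegative on $\Gamma$. Its gradient has norm $\gamma\sqrt{2/m}$. At a point at distance $r$ from $\Gamma$, we therefore have

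$$
\ell+f_n\ge-\gamma\sqrt{2/m}\;r+\frac{\gamma r^2}{2\rho m}\ge-\gamma\rho .
$$

Rearranging gives the claim. ∎

Let $\omega=-GD(1-\beta)/(2q)$. At a coin with word $s$, we have exactly $Q_n(y)=\omega-\gamma\operatorname{agr}(s,y)$. At any other non-leaf node with word $s$, the $j$th child has label $s_j$, and the average of $x_j(s_j)$ over $j$ is $\operatorname{agr}(s,x)$. Applying Lemma 12 at depths $T-1,\dots,1$ thus adds an error of at most $2\gamma\rho$ each time. Since $2\gamma\rho T=\gamma/16$, the word $s$ of the root satisfies

$$
\omega-\gamma\operatorname{agr}(s,y)-\frac\gamma{16}\;\le\;F(y)\;\le\;\omega-\gamma\operatorname{agr}(s,y). \tag{8}
$$

In particular, $F^\star\le\omega-\gamma$. If $F(y)-F^\star\le\gamma/4$, then (8) gives $\operatorname{agr}(s,y)\ge11/16$.

For a word $s'$ with another label, (P1) gives $\operatorname{agr}(s,y)+\operatorname{agr}(s',y)\le1+\rho$, and so $\operatorname{agr}(s',y)<11/16$. Any word of $\bigcup_b\mathcal C_b$ with the largest agreement with $y$ therefore carries the label of the root.

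### D.3 Few samples do not reveal that label

Only samples drawn at coins carry information. We let the algorithm sample any coin directly, which can only help it. Set

$$
\theta=(2eq^2)^{-2}\qquad\text{and}\qquad n_0=\left\lfloor\frac{\theta^2}{q^3\beta^2}\right\rfloor .
$$

**Lemma 13 (Hiding the label).** *An adaptive algorithm that always uses fewer than $N_0=\tau^{T-1}(n_0+1)$ samples finds the label of the root with probability at most $1/q+\theta$.*

*Proof.* We proceed in four steps.

*Reduction to exact reads.* Let $P$ be the uniform law on $\mathbb F_q$. Since $\mathrm{KL}(P_b\|P)\le\chi^2(P_b\|P)\le q\beta^2$, Pinsker's inequality gives

$$
\sum_{z\in\mathbb F_q^{n_0}}\min_bP_b^{\otimes n_0}(z)\;\ge\;1-\sum_b\mathrm{TV}\big(P_b^{\otimes n_0},P^{\otimes n_0}\big)\;\ge\;1-q\sqrt{n_0q\beta^2}\;\ge\;1-\theta .
$$

Hence $P_b^{\otimes n_0}=(1-\theta)\nu+\theta\nu_b$ for probability laws $\nu$ and $\nu_b$, where $\nu$ does not depend on $b$.

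Declare each coin *leaked* with probability $\theta$, independently of everything else. A simulator reads the labels of all leaked coins. It generates the first $n_0$ samples of a coin from $\nu_b$ if the coin is leaked, and from $\nu$ otherwise. When more samples of a coin are requested, it reads the label and continues with $P_b$. This simulation is exact. It reads the labels of fewer than $\tau^{T-1}$ non-leaked coins.

*Sets that carry no information.* Let $A$ be a fixed set of coins. Say that a coin is *covered* if it belongs to $A$. Say that a higher node is covered if more than $2\tau$ of its children are covered. We claim that if a node is not covered, then the joint law of the labels of $A$ in its subtree does not depend on its own label.

This is trivial for a coin. For a higher node, condition on the labels of its children. Their subtrees are then independent. By induction, the contribution of an uncovered child does not depend on that child's label. There are at most $2\tau$ covered children, and by (P2) the joint law of their labels does not depend on the label of the node. The claim follows.

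*The effect of leaks.* Call a coin *bad* if it is leaked. Call a higher node bad if at least $\tau$ of its children are bad. By induction and independence, every node is bad with probability at most $\theta$, because

$$
\binom m\tau\theta^\tau\le(2eq^2\theta)^\tau=\theta^{\tau/2}\le\theta .
$$

A higher node that is covered and not bad has at least $\tau$ children that are covered and not bad. So if the root is not bad, any set that covers it contains at least $\tau^{T-1}$ non-leaked coins.

*Adaptivity.* Condition on a set of leaks for which the root is not bad, and on all internal randomness of the simulator and the algorithm. These are independent of the labels. The simulator becomes a deterministic decision tree. Each of its outcomes is the event that the labels on a particular set $A$ take particular values, and that set does not cover the root. By the claim, the probability of each outcome does not depend on the label of the root. The guess is therefore correct with conditional probability $1/q$. The root is bad with probability at most $\theta$, which proves the lemma. ∎

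### D.4 Proof of Proposition 8

Suppose that on every instance an algorithm has expected error at most $\varepsilon=\gamma/16$ and uses at most $N_0/4$ samples in expectation. Run it on the random instance of Section 5, and stop it before its $N_0$th sample.

By Markov's inequality, applied twice, with probability at least $1/2$ the algorithm finishes in time and has error at most $\gamma/4$. By Appendix D.2, its output then determines the label of the root. This contradicts Lemma 13, since $1/q+\theta<1/2$. Therefore

$$
N^\star\ge\frac{N_0}4\ge\frac{\theta^2}{4q^3\beta^2}\,\tau^{T-1}\ge c\,T^{-11}\,S\left(\frac{c\,W}{T^4}\right)^{T-1}.\qquad∎
$$
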